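\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\cst}{\mathrm{const}}

\title{On the finiteness of central configurations\\ for homogeneous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yu and Zhu showed that four nonzero real masses have finitely many Newtonian central configurations with nonzero multiplier. We prove this for every potential $r^{-a}$, $a>0$, and every multiplier. We also prove that any number $N$ of positive masses have finitely many central configurations when $a$ is irrational. For each $N$, at most finitely many exponents can be exceptional.
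\end{abstract}

\textbf{2020 AMS Subject Classification}: 70F10, 70F15, 03C64.

\tableofcontents

\section{Introduction}

This paper concerns the number of central configurations when the exponent of the potential is a real parameter. For four bodies we refine the singular sequences of Albouy and Kaloshin, and obtain finiteness with no exceptional masses and no exceptional positive exponent. For more bodies we use a transcendence theorem of Ax.

Distinct points $q_1,\dots,q_N$ of a Euclidean space, with masses $m_1,\dots,m_N$, form a \emph{central configuration} for the exponent $a$ if, for some choice of the origin and some real multiplier $\lambda$,
\begin{equation}\label{cc}
\sum_{j\ne i}\frac{m_j(q_j-q_i)}{r_{ij}^{a+2}}=-\lambda q_i,\qquad r_{ij}=|q_j-q_i|,\qquad i=1,\dots,N.
\end{equation}
We count them up to similarity, in all dimensions together. Newton's law is the case $a=1$.

Smale's sixth problem \cite{Sm} asks for finiteness in the plane, for $a=1$ and positive masses. Hampton and Moeckel \cite{HM} solved it for $N=4$. Albouy and Kaloshin \cite{AK} solved it for $N=5$ outside a set of masses of codimension two. The preprints \cite{To,CT,LL} remove this set, and work on $N=6$ is under way \cite{CT2}. For masses of arbitrary sign, Roberts \cite{Rob} found a continuum with $N=5$, while Yu and Zhu \cite{YZ} proved finiteness for $N=4$, $a=1$, $\lambda\neq0$.

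Less is known for other exponents. There are results for generic masses in dimension $N-2$ \cite{Di}, bounds on the number of nondegenerate configurations \cite{NWW}, and a classification for four equal masses \cite{Ha,HS}.

The method of \cite{AK,YZ} follows a hypothetical continuum to infinity in the complex domain, and reads conditions on the masses from the leading terms. Two difficulties appear when $a$ varies. The conditions depend on $a$, so they cannot be compared by a single elimination. Moreover, the equations are not algebraic when $a$ is irrational. We attach a path of solutions to each term of a singular sequence. This makes sense for any real $a$, and gives access to the terms beyond the leading one. The resulting conditions are strong enough to be compared by hand.

Our results are the following.

\begin{theorem}\label{main}
Let $a>0$ be real, and let $m_1,m_2,m_3,m_4$ be real and nonzero. Then there are finitely many central configurations. Their number is bounded independently of $a$ and of the masses.
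\end{theorem}

\begin{theorem}\label{mainN}
For each $N$ there is a finite set $E_N$ of rational numbers with the following property. If $a\in\R\setminus E_N$, then any $N$ positive masses have finitely many central configurations. Their number is bounded in terms of $N$ alone.
\end{theorem}

The main theorem of \cite{YZ} is the case $a=1$, $\lambda\ne0$ of Theorem \ref{main}; our proof does not use it. Theorem \ref{main} fails for five bodies, because Roberts' example exists for every $a$: put unit masses at $(\pm\cos\theta,0)$, $(0,\pm\sin\theta)$ and the mass $-2^{-a-1}$ at the origin. Exceptional exponents do occur in Theorem \ref{mainN}, as shown by Nurowski's continua \cite{Nu} for $a=-4,-6,\dots$ and suitable $N$. We do not determine $E_N$, so Theorem \ref{mainN} does not decide the Newtonian case of Smale's problem.

Section \ref{pre} fixes the notation and the equations. Section \ref{rules} introduces the singular sequences and two rules. Section \ref{prob} derives the constraints on the masses. Theorem \ref{main} is proved in Sections \ref{fin1} and \ref{fin2}, and Theorem \ref{mainN} in Section \ref{finN}. One computation, needed only for $a=2$, is given in the Appendix.

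\section{Preliminaries}\label{pre}

Set
\[
b=1+\frac a2,\qquad m=\sum m_i,\qquad U=\sum_{i<j}m_im_jr_{ij}^{-a},\qquad I=\sum m_i|q_i|^2 .
\]
If $\lambda\ne0$, then \eqref{cc} implies $\sum m_iq_i=0$. The \emph{shape} of a configuration is the vector $(r_{ij}/r_{12})$.

The real exponential field is o-minimal \cite{Wi} and has analytic cell decomposition \cite{DM}. Thus a set defined by a first-order formula in polynomials and real exponentials is a finite union of connected analytic manifolds. In a family of such sets, the finite members have bounded cardinality, and the parameters of the infinite members form again such a set. This applies to the shapes of the solutions of \eqref{cc} in $\R^{N-1}$, with $a$ and the masses as parameters. The uniform bounds in both theorems therefore follow from finiteness.

\begin{lemma}\label{arc}
Let $a\ne-2$. If there are infinitely many central configurations, then there is a real analytic arc of solutions of \eqref{cc} with constant $\lambda$, constant dimension and nonconstant shape. If $\lambda\ne0$, then $U$ and $I$ are constant on it.
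\end{lemma}

\begin{proof}
Dilate so that $\lambda\in\{0,\pm1\}$. The solutions of each dimension form finitely many connected analytic manifolds, and on one of them the shape is not constant. Take an arc in it. Multiplying \eqref{cc} by $m_iq_i$, or by $m_iq_i'$, and summing gives $U=\lambda I$ and $U'=-\frac a2\lambda I'$. Hence $(a+2)\lambda I'=0$.
\end{proof}

We call it \emph{the arc}, and seek a contradiction. Until Section \ref{finN} we assume $N=4$ and $b>1$, and write $\gamma=1/b$.

\subsection{Dziobek's equations}

We recall the equations of \cite{Dz}. Suppose that $\lambda=\kappa m$, where we take $\kappa=0$ if $\lambda=0$. Then \eqref{cc} gives
\begin{equation}\label{stress}
\sum_{j\ne i}m_j(r_{ij}^{-2b}-\kappa)(q_j-q_i)=0 .
\end{equation}
A configuration of dimension two has, up to a factor, exactly one affine dependence $\sum\delta_i=0$, $\sum\delta_iq_i=0$. Consider the symmetric matrix with zero row sums and off-diagonal entries $m_im_j(r_{ij}^{-2b}-\kappa)$. By \eqref{stress} each row is an affine dependence. So for some real $\nu$,
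\begin{equation}\label{dz0}
m_im_j(r_{ij}^{-2b}-\kappa)=\nu\delta_i\delta_j,\qquad \sum_j\delta_jr_{ij}^2\ \text{ is independent of } i .
\end{equation}
The second statement holds for any affine dependence.

The next lemma is Albouy's symmetry theorem \cite{Al}. We include a proof, along his lines, of the form that we need.

\begin{lemma}\label{sym}
If the four masses are equal, then two of the $\delta_i$ in \eqref{dz0} are equal.
\end{lemma}

\begin{proof}
Take $m_i=1$. Four coplanar points are not equidistant, so $\nu\ne0$. Then $r_{ij}^2=\varphi(\delta_i\delta_j)$, where $\varphi(y)=(\kappa+\nu y)^{-\gamma}$ is monotone and strictly convex. If the $\delta_i$ are distinct, we may assume $\delta_1<\delta_2<\delta_3<\delta_4$ and $\delta_3>0$. Put $H_i=\sum_j\delta_jr_{ij}^2$, and denote divided differences by brackets. The equation $H_1=H_2$ reads
\[
r_{12}^2=\delta_3^2\varphi[\delta_1\delta_3,\delta_2\delta_3]+\delta_4^2\varphi[\delta_1\delta_4,\delta_2\delta_4],
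\]
so $\varphi$ increases. The second divided difference of $H_2,H_3,H_4$ at the nodes $\delta_2,\delta_3,\delta_4$ equals
\[
\delta_1^3\varphi[\delta_1\delta_2,\delta_1\delta_3,\delta_1\delta_4]+\delta_1\varphi[\delta_2\delta_3,\delta_2\delta_4]
+(\delta_2-\delta_3-\delta_4)\delta_3\delta_4\varphi[\delta_2\delta_3,\delta_2\delta_4,\delta_3\delta_4].
\]
It should vanish, but all three terms are negative.
\end{proof}

\section{Rules for singular sequences}\label{rules}

Let $c>0$. Consider a nonconstant analytic arc $(s,t)=(s_{ij},t_{ij})_{i<j}$ in $(\C^*)^{12}$, on which each $t_{ij}$ is a constant of modulus one times a branch of $s_{ij}^{-c}$. Let $W$ be its Zariski closure. \emph{Every polynomial identity on the arc holds on $W$.} For $P=(s,t)\in W$ and $z\in\C^6$ put
\[
P_z=\bigl(s_{ij}\exp z_{ij},\ t_{ij}\exp(-cz_{ij})\bigr),\qquad Z_P=\{z: P_z\in W\}.
\]
Let $\cA$ be the set of $P\in W$ such that $|t_{ij}|=|s_{ij}|^{-c}$ for all $i<j$, and the analytic set $Z_P$ has positive dimension at $0$. The set $\cA$ contains the arc. It is closed, by the upper semicontinuity of the fibre dimension of a holomorphic map.

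For $P\in\cA$, let $Z$ be an irreducible component of $Z_P$ of positive dimension through $0$. Then $P_z\in\cA$ for all $z\in Z$. Since $Z$ is path connected and unbounded, it contains a path $K$ starting at $0$ with $\max_K\|z\|=1$.

\begin{definition}
A singular sequence is a sequence $P^{(n)}\in\cA$ which leaves every compact subset of $(\C^*)^{12}$, together with such paths $K_n$.
\end{definition}

We pass to subsequences without mention. As in \cite{AK}, the symbols $f\sim g$, $f\prec g$, $f\preceq g$ mean that $f/g$ tends to $1$, tends to $0$, is bounded. We write $f\approx g$ if $f\preceq g\preceq f$. All estimates are uniform on $K_n$; note that each coordinate changes by a bounded factor along $K_n$. A \emph{constant} may depend on $n$, but not on the point of $K_n$.

The first rule takes the place of the dominating polynomials of \cite{AK}.

\begin{lemma}[Rule I]
Let $f$ be a Laurent polynomial in $(s,t)$. If every singular sequence has a subsequence along which $f\to0$, then $f=0$ on $\cA$. In particular, $f$ is not a monomial.
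\end{lemma}

\begin{proof}
Otherwise $|f|$ has a positive maximum on $\cA$, attained on a compact set. Choose $P$ in this set maximizing $\sum(\log|s_{ij}|)^2$. By the maximum principle, $f(P_z)$ is constant on $Z$. Hence on $Z$ we have $\sum(\log|s_{ij}|+\operatorname{Re}z_{ij})^2\le\sum(\log|s_{ij}|)^2$, that is,
\[
2\operatorname{Re}\sum z_{ij}\log|s_{ij}|\le-\sum(\operatorname{Re}z_{ij})^2 .
\]
The left side has a maximum at $z=0$, so it vanishes on $Z$. Then $\operatorname{Re}z=0$ on $Z$, and $Z$ is a point, a contradiction.
\end{proof}

Let $x$ be a continuous nonvanishing function on each $K_n$, and define its powers by a continuous logarithm. We call $x$ a \emph{parameter} if $s_{ij}\sim\cst\cdot x^{k_{ij}}$ for all $i<j$, where the real numbers $k_{ij}$ are independent of $n$ and not all zero.

\begin{lemma}[Rule II]
Let $x$ be a parameter, let $\mu_1,\dots,\mu_r$ be fixed distinct real numbers, and let $C_1,\dots,C_r$ be constants. If $\sum C_kx^{\mu_k}\prec x^{\mu_r}$, then $C_r\to0$.
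\end{lemma}

\begin{proof}
Put $w=\log x-\log x(P^{(n)})$. Then $z_{ij}=k_{ij}w+o(1)$, so $\max_{K_n}|w|\approx1$. The sets $w(K_n)$ thus converge, in the Hausdorff sense, to a connected compact set with more than one point. The hypothesis reads $\sum C_k'\exp(\mu_kw)\to0$, with constants $C_k'$ and $C_r'=C_r$. If $\max|C_k'|$ does not tend to zero, divide by it and pass to the limit. We get a nonzero entire function which vanishes on that compact set. This is impossible.
\end{proof}

\section{Problematic sequences with non-vanishing total mass}\label{prob}

In this section and the next, the arc consists of configurations of dimension two, and $m\lambda\ne0$. Dilate so that $\kappa=\pm1$. Set $t_{ij}=\kappa r_{ij}^{-2b}$ and $s_{ij}=\theta r_{ij}^2$, where $\theta=1$ if $\kappa=1$, and $\theta=\exp(\pi\sqrt{-1}/b)$ otherwise. We apply Section \ref{rules} with $c=b$. If $b$ is an integer, then $t_{ij}=s_{ij}^{-b}$ on $W$.

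By \eqref{dz0}, there are complex numbers $d_i$ and $h$ such that, with $\Delta_i=m_id_i$,
\begin{equation}\label{dz}
t_{ij}=1+d_id_j,\qquad \sum\Delta_i=0,\qquad \sum_{j\ne i}\Delta_js_{ij}=h\quad(i=1,\dots,4).
\end{equation}
On the hyperplane $\sum\Delta_i=0$ the two largest $|d_i|$ are comparable, so the map $d\mapsto t$ is proper. Hence the solvability of \eqref{dz} is a Zariski closed condition, and it holds on all of $W$. Put
\[
p_{ij}=m_im_js_{ij},\qquad u_{ij}=p_{ij}t_{ij},\qquad e_{ij}=u_{ij}-p_{ij}=\Delta_i\Delta_js_{ij}.
\]
On $\cA$ we have $|u_{ij}|=|m_im_j||t_{ij}|^{1-\gamma}$. For $\{i,j,k,l\}=\{1,2,3,4\}$, equations \eqref{dz} imply
\begin{equation}\label{lin}
\sum_{j\ne i}e_{ij}=h\Delta_i,\qquad e_{ij}-e_{kl}=h(\Delta_i+\Delta_j),\qquad e_{ij}+e_{jk}+e_{ik}=-h\Delta_l .
\end{equation}
In particular $\sum_{i<j} e_{ij}=0$. By Lemma \ref{arc}, $S=\theta mI$ is a fixed number, and on $W$
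\begin{equation}\label{cons}
\sum_{i<j}p_{ij}=\sum_{i<j}u_{ij}=S .
\end{equation}
We say that the masses are \emph{paired} if, after renumbering, $m_1=m_2$ and $m_3=m_4$.

\subsection{Sequences with bounded $d$}

\begin{lemma}\label{types}
If $d$ is bounded along a singular sequence, then after renumbering its limit is of one of two types.
\begin{description}
\item[Type I:] $d_1=d_2$, $d_3=d_4$, and $(m_1+m_2)(m_3+m_4)\ne0$. Exactly $t_{13},t_{14},t_{23},t_{24}$ tend to $0$, and $e_{13}\sim e_{24}\sim-e_{14}\sim-e_{23}$.
\item[Type II:] $\Delta_1=\Delta_2=-\Delta_3=-\Delta_4$ and $m_1m_2=m_3m_4=-\Delta_1^2$. Exactly $t_{12},t_{34}$ tend to $0$.
\end{description}
In particular, only finitely many limits of $d$ are possible.
\end{lemma}

\begin{proof}
Let $G$ be the graph of the edges $ij$ with $t_{ij}\to0$, and let $R=\max|s_{ij}|\to\infty$. The limits $\bar e$, $\bar h$ of $e/R$, $h/R$ at $P^{(n)}$ satisfy \eqref{lin}. The vector $\bar e$ is nonzero and supported on $G$.

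If the vertex $4$ is isolated in $G$, then $h$ is bounded by \eqref{dz}, so $\bar h=0$. If $G$ is the star with center $4$, then $\bar h=0$ by the last equation of \eqref{lin}. In both cases the first equation gives $\bar e=0$, which is false. So $G$ contains two opposite edges.

If $G=\{12,34\}$, then $\bar e_{12}=\bar h\Delta_1=\bar h\Delta_2$ and $\bar e_{34}=\bar h\Delta_3=\bar h\Delta_4$, which gives Type II. Otherwise we may assume that $G$ contains $13,23,24$. Then in the limit $d_1=d_2$, $d_3=d_4$, $d_1d_3=-1$, and
\[
(m_1+m_2)d_1+(m_3+m_4)d_3=0.
\]
As $m\ne0$, neither coefficient vanishes and $d_1\ne d_3$. So $12,34\notin G$. Now \eqref{lin} gives $\bar h=0$ and the stated equivalences.
\end{proof}

Types I and II correspond to Diagrams I and II of \cite{YZ}.

\begin{proposition}\label{typeI}
In Type I we have $m_1=m_2$ and $m_3=m_4$.
\end{proposition}

\begin{proof}
In this proof $i\in\{1,2\}$ and $j\in\{3,4\}$. Put $\varepsilon_{13}=\varepsilon_{24}=1$ and $\varepsilon_{14}=\varepsilon_{23}=-1$. Let $1/\xi$ be the mean of the four numbers $\varepsilon_{ij}e_{ij}$, and put $\eta=\xi^b$. By \eqref{lin}, $\varepsilon_{ij}e_{ij}=1/\xi+a_{ij}$, where
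\begin{gather*}
a_{13}=\beta+\tfrac{\alpha_1}2,\quad a_{14}=\beta-\tfrac{\alpha_1}2,\quad a_{24}=-\beta+\tfrac{\alpha_2}2,\quad a_{23}=-\beta-\tfrac{\alpha_2}2,\\
\alpha_i=h\Delta_i-e_{12},\qquad \beta=\frac{h(\Delta_3-\Delta_4)}4,\qquad h=\frac{e_{12}-e_{34}}{\Delta_1+\Delta_2}.
\end{gather*}
The first two equations of \eqref{dz} give
\[
d_1^2=\frac{m_3(1-t_{13})+m_4(1-t_{14})}{m_1+m_2(1-t_{23})/(1-t_{13})},
\]
and they express $d$ as a holomorphic function of $(t_{13},t_{14},t_{23})$ near $0$. On $K_n$, the functions $s_{12},s_{34}$ are bounded constants times $t_{12}^{-\gamma},t_{34}^{-\gamma}$. So the $a_{ij}$ are holomorphic in $(t_{13},t_{14},t_{23})$ and these two constants, and $\xi\to0$ is a parameter. Since $e_{ij}=m_im_j(t_{ij}-1)s_{ij}$, we have
\[
t_{ij}=C_{ij}\,\eta\,(1-t_{ij})^b(1+a_{ij}\xi)^{-b},\qquad |C_{ij}|=|m_im_j|^b,
\]
with constants $C_{ij}$. We may assume that all six constants converge. By the implicit function theorem, these four equations define the $t_{ij}$ as holomorphic functions of two independent variables $\xi,\eta$ and of the constants. They are divisible by $\eta$. Consider the holomorphic function $\Phi=-\eta^{-1}\sum\varepsilon_{ij}\log(1-t_{ij})=\sum\Phi_{kl}\xi^k\eta^l$. It satisfies
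\begin{equation}\label{Phi}
\Phi=\sum\frac{\varepsilon_{ij}C_{ij}}{(1+a_{ij}\xi)^{b}}+\Bigl(\frac12-b\Bigr)\eta\sum\frac{\varepsilon_{ij}C_{ij}^2}{(1+a_{ij}\xi)^{2b}}+O(\eta^2),
\end{equation}
where $a_{ij}=a_{ij}^0+O(\eta)$, and the superscript $0$ denotes the value at $t_{ij}=0$.

By \eqref{dz}, $(1-t_{13})(1-t_{24})=(1-t_{14})(1-t_{23})$. So $\Phi(\xi,\xi^b)=0$ on $K_n$. Apply Rule II to the truncations of this series, and replace the constants by their limits. We obtain
\begin{equation}\label{coef}
\sum_{k+bl=\mu}\Phi_{kl}=0\qquad\text{for every }\mu .
\end{equation}

The case $\mu=0$ gives $\sum\varepsilon_{ij}C_{ij}=0$. If $b$ is not an integer, then $\mu=b$ gives $\sum\varepsilon_{ij}C_{ij}^2=0$, so $\{C_{13},C_{24}\}=\{C_{14},C_{23}\}$. If $b$ is an integer, then $C_{ij}=(-\varepsilon_{ij}m_im_j)^b$. For odd $b$ we get $(m_1^b+m_2^b)(m_3^b+m_4^b)=0$, contrary to Lemma \ref{types}. For even $b$ we get $(m_1^b-m_2^b)(m_3^b-m_4^b)=0$. So, after exchanging the two pairs if necessary,
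\[
C_{13}=C_{14}=:C_1,\qquad C_{23}=C_{24}=:C_2 .
\]
Hence $|m_3|=|m_4|$, so $m_3=m_4$ and $\beta^0=0$. Moreover $\Phi(0,\eta)\equiv0$, because $t_{i3}=t_{i4}$ at $\xi=0$.

Let $b\ne2$. For $\mu=1,3$, the only term left in \eqref{coef} is $\Phi_{\mu0}$. Therefore
\[
C_1\alpha_1^0+C_2\alpha_2^0=C_1(\alpha_1^0)^3+C_2(\alpha_2^0)^3=0 .
\]
Either $|C_1|=|C_2|$, or $\alpha_1^0=\alpha_2^0=0$. The latter means that $h\Delta_1=h\Delta_2=e_{12}\ne0$ in the limit. Both alternatives give $m_1=m_2$. The case $b=2$ is completed in the Appendix.
\end{proof}

\begin{proposition}\label{typeII}
If $b=2$ and Type II occurs, then the masses are paired.
\end{proposition}

\begin{proof}
Let $R=|s_{12}|$. By \eqref{cons}, $s_{12}+s_{34}$ is bounded. So $t_{34}-t_{12}=O(R^{-3})$, while $h=O(R)$. By \eqref{lin},
\[
(e_{13}-e_{24})(e_{14}-e_{23})=h^2(\Delta_3\Delta_4-\Delta_1\Delta_2)=h^2m_1m_2(t_{34}-t_{12})\to0 .
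\]
We may assume $e_{13}-e_{24}\to0$ at $P^{(n)}$. Then $s_{13}$ and $s_{24}$ have the same limit, and so do $t_{13}$ and $t_{24}$. This reads $1+m_2/m_3=1+m_3/m_2\ne0$. Hence $m_2=m_3$ and $m_1=m_4$.
\end{proof}

\subsection{Sequences with unbounded $d$}

Let $D=\max|d_i|\to\infty$. At least two $d_i$ have order $D$. If only two did, a single $u_{ij}$ would dominate in \eqref{cons}. So we may assume $d_1\approx d_2\approx d_3\approx D$, and then $t_{12}\approx t_{13}\approx t_{23}\approx D^2$. Write $\tau_i=t_{i4}$.

\begin{proposition}\label{unb}
(i) If $b\ne2$, or if the masses are paired, then $\tau_i\succ D^{-2}$ for $i=1,2,3$. Thus $t_{12}t_{34}$, $t_{13}t_{24}$ and $t_{14}t_{23}$ tend to infinity.

(ii) If $b=2$, then $\tau_i\succeq D^{-2}$ for $i=1,2,3$. If moreover $m_1+m_2+m_3\ne0$, then $\tau_1\tau_2\tau_3\succeq D^{-4}$.
\end{proposition}

\begin{proof}
Put $x=d_4^2$ and $\ell=m_1+m_2$. Multiplying $\sum\Delta_i=0$ by $d_4$ gives
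\begin{equation}\label{tau}
m_3(1-\tau_3)=-\ell+m_1\tau_1+m_2\tau_2+m_4x .
\end{equation}
If all $\tau_i\to0$, then $x\to0$ and $m_1+m_2+m_3=0$. So the last assertion of (ii) follows from the first.

Assume from now on that $\tau_1\preceq\tau_2\preceq\tau_3$ and $\tau_1\preceq D^{-2}$. Then $x\approx D^{-2}$. Since $\sum p_{ij}$ is bounded, $\tau_2\approx\tau_1\preceq x$. Since $1-\tau_3=-d_3d_4\approx1$, equation \eqref{tau} shows that $\zeta=-\ell/m_3$ is nonzero and that $\tau_3=1-\zeta+O(x)$.

From $xt_{jk}=x+(1-\tau_j)(1-\tau_k)$ we obtain, for $i=1,2$,
\begin{align*}
xt_{12}&=1+x-\tau_1-\tau_2+O(x^2),\\
xt_{i3}/\zeta&=1-\tau_i-\bigl(m_1\tau_1+m_2\tau_2+(m_3+m_4)x\bigr)/\ell+O(x^2).
\end{align*}
On $K_n$, with principal powers of these three quantities,
\[
x^{1-\gamma}(u_{23},u_{13},u_{12})=\bigl(A_1(xt_{23}/\zeta)^{1-\gamma},\ A_2(xt_{13}/\zeta)^{1-\gamma},\ A_3(xt_{12})^{1-\gamma}\bigr).
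\]
The constants satisfy $|A_1|=|m_2m_3||\zeta|^{1-\gamma}$, $|A_2|=|m_1m_3||\zeta|^{1-\gamma}$ and $|A_3|=|m_1m_2|$. Thus \eqref{cons} becomes
\begin{equation}\label{E}
S=x^{\gamma-1}\bigl[A+(1-\gamma)(Bx+N_1\tau_1+N_2\tau_2)+O(x^2)\bigr]+u_{14}+u_{24}+u_{34},
\end{equation}
where
\begin{align*}
A&=A_1+A_2+A_3,& N_1&=-A_2-A_3-m_1(A_1+A_2)/\ell,\\
B&=A_3-(m_3+m_4)(A_1+A_2)/\ell,& N_2&=-A_1-A_3-m_2(A_1+A_2)/\ell .
\end{align*}
The $u_{i4}$ are bounded, so $A\to0$. Hence $B\sim A_3m/\ell\approx1$ and $N_1+N_2=-2A\to0$.

By \eqref{dz}, $\Delta_4(s_{14}-s_{34})=(\Delta_1-\Delta_3)s_{13}+\Delta_2(s_{23}-s_{12})$, and likewise with $1,2$ exchanged. Multiplying by $d_4$ and substituting $s_{jk}=u_{jk}/(m_jm_kt_{jk})$, we find
\begin{equation}\label{F}
m_im_4(s_{i4}-s_{34})=-N_ix^{\gamma-1}+O(x^\gamma),\qquad i=1,2 .
\end{equation}

If $\zeta\ne1$, then $s_{34}$ and $u_{34}$ are bounded and equal to $\cst+O(x)$.

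If $\zeta=1$, then $m_1+m_2+m_3=0$ and $\sum_{i\le3} m_i\tau_i=-m_4x$. So $\tau_3\approx x$ and $s_{34}\approx x^{-\gamma}$. In this case $N_1\approx N_2\approx1$. Indeed, $N_i=A_i-m_iA_3/m_3+o(1)$. If $N_1,N_2\to0$, then $|m_1|=|m_2|=|m_3|$, which is impossible for three nonzero real numbers with sum zero.

\textbf{Case 1: $b<2$.} Here $s_{14}\succeq x^{-\gamma}\succ x^{\gamma-1}$. So \eqref{F} gives $s_{14}\sim s_{24}\sim s_{34}$, and $\zeta=1$. Hence $\tau_i\sim\cst\cdot\tau_3$. With $\sum m_i\tau_i=-m_4x$ and $\tau_3\approx x$, this gives $\tau_i\sim\cst\cdot x$. Thus $x$ is a parameter, and
\[
u_{14}+u_{24}+u_{34}\sim-m_4^2xs_{34}\sim Cx^{1-\gamma}
\]
with a constant $C\approx1$. Now \eqref{E} reads $Ax^{\gamma-1}-S+Cx^{1-\gamma}\prec x^{1-\gamma}$, contrary to Rule II.

\textbf{Case 2: $b>2$.} For every value of $\zeta$, \eqref{F} gives $p_{i4}\sim-N_ix^{\gamma-1}$ for $i=1,2$. If $\zeta=1$, then $\tau_1\approx\tau_2\approx x^{b-1}\prec x$, so $\tau_3\sim-m_4x/m_3$. Thus $x$ is always a parameter. For $i=1,2$ we have
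\[
N_i\tau_ix^{\gamma-1}\sim-u_{i4}\preceq x^{1-\gamma}\prec x^\gamma .
\]
Also $u_{34}=\cst+o(x^\gamma)$. So \eqref{E} reads $Ax^{\gamma-1}+\cst+(1-\gamma)Bx^\gamma\prec x^\gamma$, contrary to Rule II.

\textbf{Case 3: $b=2$.} By \eqref{F}, $s_{14}\preceq x^{-1/2}$, which proves (ii). It remains to show that the masses are not paired. Since $u_{ij}^2=m_i^2m_j^2t_{ij}$, we have
\[
A_1=\pm m_2m_3\sqrt\zeta,\qquad A_2=\pm m_1m_3\sqrt\zeta,\qquad A_3=\pm m_1m_2 .
\]
We may take the signs independent of $n$. Then $A=0$. This forces $\zeta>0$, so $m_3\ell<0$ and $N_1=-N_2$ is real.

If $\zeta=1$, then $\pm m_1^{-1}\pm m_2^{-1}\pm m_3^{-1}=0$. This fails for masses proportional to a permutation of $(1,1,-2)$. So $m_1,m_2,m_3$ are distinct, and the masses are not paired.

If $\zeta\ne1$, then \eqref{F} gives $N_i\ne0$ and $p_{i4}=-N_ix^{-1/2}/v_i$, with $v_i=1+O(x^{1/2})$. Thus $\tau_i=m_i^2m_4^2v_i^2x/N_i^2$, and
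\[
\tfrac12N_i\tau_ix^{-1/2}+u_{i4}=\frac{m_i^2m_4^2}{2N_i}(v_i^2-2v_i)x^{1/2}=-\frac{m_i^2m_4^2}{2N_i}x^{1/2}+O(x^{3/2}).
\]
Expand $u_{34}=\pm m_3m_4\sqrt{\tau_3}$ by means of \eqref{tau}. Then \eqref{E} becomes
\[
\cst+\frac12\Bigl[B-\frac{m_4^2(m_1^2-m_2^2)}{N_1}\Bigr]x^{1/2}+C\Bigl[m_4+\frac{m_4^2(m_1^3+m_2^3)}{N_1^2}\Bigr]x\prec x,
\]
with a constant $C\approx1$. As $x$ is a parameter, both brackets vanish by Rule II. The first gives $m_1\ne m_2$. The second gives $m_4\ell<0$. Together with $m_3\ell<0$, this gives $m_3+m_4\ne m_1+m_2$. Hence the masses are not paired.
\end{proof}

\section{Finiteness in dimension two with $m\lambda\ne0$}\label{fin1}

\begin{theorem}\label{thmA}
The arc cannot consist of configurations of dimension two with $m\lambda\ne0$.
\end{theorem}

\begin{proof}
\textbf{Case 1: $b=2$ and the masses are not paired.} By Propositions \ref{typeI} and \ref{typeII}, $d$ is unbounded along every singular sequence. Fix a numbering with $m_1+m_2+m_3\ne0$, and put
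\[
\Psi=(t_{12}t_{13}t_{23})^3(t_{14}t_{24}t_{34})^4 .
\]
We use Proposition \ref{unb}(ii). If $d_1,d_2,d_3$ have order $D$, then $\Psi\succeq D^{18}D^{-16}$. If another triple has order $D$, then $\Psi\succeq D^{-6}D^{8}$. So the monomial $1/\Psi$ always tends to $0$, contrary to Rule I.

\textbf{Case 2: $b\ne2$ or the masses are paired.} Following \cite{AK,YZ}, we use a product over opposite edges. We claim that one of the three products $t_{ij}t_{kl}$ has a nonzero limit along every sequence of Type I or II.

If the masses are not paired, Type I does not occur. If Type II occurred for all three pairs of opposite edges, we would have $m_1m_2=m_3m_4$, $m_1m_3=m_2m_4$ and $m_1m_4=m_2m_3$. These equations imply that the masses are paired.

If $m_1=m_2\ne m_3=m_4$, take $t_{12}t_{34}$. By Proposition \ref{typeI}, it does not tend to $0$ in Type I. In Type II this would require $m_1^2=m_3^2$, hence $m=0$.

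If all masses are equal, then by Lemma \ref{sym} and analyticity we may assume $s_{13}=s_{14}$ on the arc, and so on $W$. Thus $t_{13}\to0$ if and only if $t_{14}\to0$. Both can tend to $0$ only in Type I, where $s_{13}\sim-s_{14}$, which is impossible. This leaves Type II with $t_{12},t_{34}\to0$, and we take $t_{13}t_{24}$. The claim is proved.

Let $g$ be the inverse of the chosen product. Along sequences with bounded $d$ it has finitely many possible limits $g_1,\dots,g_r$, by Lemma \ref{types}. Along the other sequences $g\to0$, by Proposition \ref{unb}(i). Rule I, applied to $g\prod(g-g_k)$, shows that $g$ takes finitely many values on $\cA$. They are nonzero, so $d$ is bounded along every singular sequence. But then the monomial $\prod t_{ij}$ always tends to $0$, contrary to Rule I.
\end{proof}

\section{Finiteness in the remaining cases}\label{fin2}

In dimension three the points are affinely independent. Then \eqref{cc} forces $\lambda\ne0$ and $m\ne0$, and \eqref{stress} shows that the tetrahedron is regular. So Theorem \ref{main} follows from Lemma \ref{arc}, Theorem \ref{thmA} and the two theorems below.

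\subsection{The collinear case}

\begin{theorem}
The arc cannot consist of collinear configurations.
\end{theorem}

\begin{proof}
Let $x_i$ be the coordinates of the bodies. Put $x_{ij}=x_j-x_i$, $f_{ij}=x_{ij}r_{ij}^{-a-2}$ and $c=a+1>1$. The equations are
\begin{equation}\label{col}
\sum_{j\ne i}m_jf_{ij}=-\lambda x_i .
\end{equation}
For $x_1<x_2<x_3<x_4$, the Pfaffian $f_{12}f_{34}-f_{13}f_{24}+f_{14}f_{23}$ is positive. So the matrix $(f_{ij})$ is invertible, and $\lambda\ne0$.

Apply Section \ref{rules} to $(s_{ij},t_{ij})=(x_{ij},f_{ij})$, and define $x_i$ on $W$ by \eqref{col}. On $W$ we have $x_{ij}=x_j-x_i$ and $\sum m_ix_i=0$. Also $I=\sum m_ix_i^2$ and $U=\sum m_im_jx_{ij}f_{ij}$ are fixed numbers.

Consider a singular sequence on which some $x_{ij}\to\infty$. Say $x_1\approx R\to\infty$. Group the bodies into clusters by the relation $x_{ij}\to0$. By \eqref{col}, the sum of $m_ix_i$ over a cluster is bounded. So the cluster of body $1$ has total mass zero, and it has two or three bodies.

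Suppose that it is $\{1,2\}$. Since $U$ is bounded, $\{3,4\}$ is also a cluster. Then $\lambda x_{34}=(m_3+m_4)f_{34}+O(1)$ gives $m_3+m_4=0$. Hence $m_2x_{12}+m_4x_{34}=0$ identically. On the arc, the terms $-m_1^2x_{12}f_{12}$ and $-m_3^2x_{34}f_{34}$ of $U$ thus have a fixed positive ratio. This persists on $W$, so $U\to\infty$, a contradiction.

So the cluster is, say, $\{1,2,3\}$, with $m_1+m_2+m_3=0$. Since $U$ is bounded, its two smallest separations have the same order $\epsilon\to0$, and then so does the third. We have $m_4x_4=-m_2x_{12}-m_3x_{13}\preceq\epsilon$, and then $x_4\preceq R^{-c}$ by \eqref{col}. Therefore
\begin{equation}\label{I}
I=-2m_4x_1x_4+m_2x_{12}^2+m_3x_{13}^2+m_4x_4^2
\end{equation}
tends to $0$. So $I=0$ and $x_4\preceq\epsilon^2/R\prec\epsilon$. It follows that
\[
x_{23}\sim m_1\rho,\qquad x_{31}\sim m_2\rho,\qquad x_{12}\sim m_3\rho,\qquad\rho\approx\epsilon .
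\]
Now \eqref{I} gives $2m_4x_1x_4\sim-m_1m_2m_3\rho^2$, whence $\epsilon^2\preceq R^{1-c}$.

By \eqref{col}, $R\preceq\epsilon^{-c}$. If $R\prec\epsilon^{-c}$, then \eqref{col} shows that $(f_{23}:f_{31}:f_{12})\to(m_1:m_2:m_3)$. This gives $|m_1|=|m_2|=|m_3|$, which is impossible. Thus $R\approx\epsilon^{-c}$ and $c(c-1)\le2$, that is, $c\le2$. If $c=2$, then $f_{ij}=\pm x_{ij}^{-2}$ on $W$, and the boundedness of $U$ gives $\pm m_1^{-2}\pm m_2^{-2}\pm m_3^{-2}=0$. In that case $m_1,m_2,m_3$ are distinct.

We now fix a numbering and a monomial $H$. If $c\ne2$, arrange that $m_2+m_3+m_4\ne0$, and let $H=x_{12}x_{13}x_{14}$. Along any sequence as above, $c<2$ and $H\approx\epsilon^{2-c}$. If $c=2$, at most two triples occur as such clusters, because three triples with sum zero force masses proportional to $(-2,1,1,1)$. Arrange that these triples contain $1$ and $2$, and let $H=x_{12}\approx\epsilon$.

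In both cases $H^k\prod_{i<j}x_{ij}\to0$ along these sequences, for a large fixed $k$. The same holds along singular sequences with all $x_{ij}$ bounded. This contradicts Rule I.
\end{proof}

\subsection{The planar case with $m\lambda=0$}

\begin{theorem}
The arc cannot consist of configurations of dimension two with $m\lambda=0$.
\end{theorem}

\begin{proof}
\textbf{Case 1: $\lambda=0$.} By \eqref{dz0} with $\kappa=0$, we have $\nu>0$, and the $\delta_i/m_i$ have a common sign. So we can write $r_{ij}^{-2}=y_iy_j$ and $\delta_i=m_iy_i^b$, with $y_i>0$. Then $\sum_{j\ne i}m_jy_j^{b-1}=hy_i$ for some $h$. Dilate each configuration so that $\sum y_i=3$. Summing over $i$ gives $\sum m_jy_j^{b-1}=h$. Hence $m_iy_i^{b-1}=h(1-y_i)$, so $h\ne0$ and
\[
G(y_i)=m_ik,\qquad G(y)=(1-y)y^{1-b},\qquad k=1/h .
\]
The shape varies, so $k$ varies. On a subarc the $y_i$ are thus analytic functions of $k$. If $b\le2$, then $G'<0$. If $b>2$, then $G$ decreases to a negative minimum and afterwards increases to $0$. In both cases each $y_i(k)$ continues analytically as $k$ moves monotonically to $0$, and it tends to $1$ or to $+\infty$. This contradicts the identity $\sum y_i(k)=3$.

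\textbf{Case 2: $m=0$, $\lambda\ne0$.} We use the mutual distances, as Celli \cite{Ce} does. Put $p_{ij}=m_im_jr_{ij}^2$. From $\sum m_i=0$ and $\sum m_iq_i=0$ we get
\begin{equation}\label{m0}
\sum_{j\ne i}p_{ij}=Im_i,\qquad p_{ij}-p_{kl}=I(m_i+m_j),\qquad p_{ij}+p_{jk}+p_{ik}=-Im_l .
\end{equation}
Take the exterior product of $q_2-q_1$ with the difference of the first two equations \eqref{cc}. Use $m_3(q_3-q_1)\wedge(q_2-q_1)=-m_4(q_4-q_1)\wedge(q_2-q_1)\ne0$, and do the same for the other pairs. This gives
\[
r_{12}^{-2b}+r_{34}^{-2b}=r_{13}^{-2b}+r_{24}^{-2b}=r_{14}^{-2b}+r_{23}^{-2b}=:y .
\]
Since $I$ is constant, \eqref{m0} turns these equations into $\psi_k(p_{1k})=y$ for $k=2,3,4$. The function $\psi_k$ is defined on the interval where its two squared distances are positive. It is analytic and strictly convex. It tends to $+\infty$ at a finite endpoint, and to $0$ at an infinite one.

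The shape varies, so $y$ varies. The branches $p_{1k}(y)$ continue analytically as $y\to+\infty$, and they tend to finite endpoints. In the limit, \eqref{m0} holds and $p$ vanishes on one edge of each opposite pair. Three such edges form a star or a triangle, so $I=0$. But then $p_{ij}=p_{kl}$, and $\psi_k(p)$ is a fixed multiple of $|p|^{-b}$. So the shape is constant, a contradiction.
\end{proof}

\section{Finiteness for $N$ positive masses}\label{finN}

Let $F$ be the field of real meromorphic functions on an open interval. Let $\dd:F\to\Omega_{F/\R}$ be the universal derivation into the K\"ahler differentials. Let $g_1,\dots,g_n$, $n\ge1$, be positive analytic functions such that no nontrivial product of integer powers of them is constant. We need two facts.

\begin{description}
\item[(A)] The field $\R(g_1,\dots,g_n,\log g_1,\dots,\log g_n)$ has transcendence degree at least $n+1$ over $\R$.
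\item[(B)] The differentials $\dd g_i/g_i$ are linearly independent over $\R$.
\end{description}

Statement (A) is Ax's theorem \cite[Theorem 3]{Ax}. For (B), we use \cite[Proposition 4]{Ros}: if $\sum c_k\,\dd f_k/f_k=0$ with real $c_k$ linearly independent over $\mathbb Q$, then each $f_k$ is algebraic over $\R$, hence constant. To deduce (B), expand the coefficients of a linear relation in a basis of the additive group that they generate.

\begin{proof}[Proof of Theorem \ref{mainN}]
Let $E_N$ be the set of exponents for which some positive masses have infinitely many central configurations. By o-minimality it is a finite union of points and intervals. So it suffices to show that it contains no irrational number.

Let $a$ be irrational, and consider the arc of Lemma \ref{arc}. Here $\lambda\ne0$, since $\lambda I=U>0$. Put
\[
s_{ij}=r_{ij}^2,\qquad t_{ij}=s_{ij}^{-b},\qquad u_{ij}=m_im_js_{ij}t_{ij}>0 .
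\]
Modulo positive constants, the $s_{ij}$ and $t_{ij}$ generate a free abelian group of rank $n\ge1$. Let $g_1,\dots,g_n$ represent a basis. In vector notation,
\[
\log s=P\log g+\cst,\qquad \log t=Q\log g+\cst,
\]
where $P,Q$ are integer matrices with $\ker P\cap\ker Q=0$. Set
\[
A=Q+P,\qquad B=Q+bP,\qquad k=\dim\ker B .
\]
We estimate the transcendence degree of $\R(g)$ in two ways.

\textbf{Step 1.} The vector $B\log g$ is constant, so $\R(\log g)$ has transcendence degree at most $k$. By (A),
\begin{equation}\label{low}
\operatorname{trdeg}_\R\R(g)\ge n-k+1 .
\end{equation}

\textbf{Step 2.} We show that $B^Tu=0$. Since $I$ and $U$ are real constants, $\dd I=\dd U=0$ in $\Omega_{F/\R}$. Multiply \eqref{cc} by $m_i\,\dd q_i$ and sum. This gives $\sum u_{ij}\,\dd s_{ij}/s_{ij}=\lambda\,\dd I=0$. As $U=\sum u_{ij}$, we also get $\sum u_{ij}\,\dd t_{ij}/t_{ij}=0$. Hence
\[
u\cdot\omega=0,\qquad\text{where}\quad \omega=\frac{\dd t}{t}+b\,\frac{\dd s}{s}=B\,\frac{\dd g}{g}.
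\]
We now use a device from Ax's proof. Differentiation along the arc extends to $\Omega_{F/\R}$ by $(f_1\,\dd f_2)'=f_1'\,\dd f_2+f_1\,\dd(f_2')$. We have $\omega'=\dd(t'/t+bs'/s)=0$. Therefore $u^{(r)}\cdot\omega=0$ for every derivative $u^{(r)}$.

Write $u=\sum\phi_l\rho_l$, with constant real vectors $\rho_l$ and analytic functions $\phi_l$ linearly independent over $\R$. The Wronskian of the $\phi_l$ is nonzero in $F$, so $\rho_l\cdot\omega=0$ for each $l$. By (B), $B^T\rho_l=0$. Thus $B^Tu=0$.

\textbf{Step 3.} The $u_{ij}$ are constant multiples of monomials in $g$, with exponent matrix $A$. So $B^Tu=0$ is a system of Laurent polynomial equations for $g$. Its Jacobian with respect to $\log g$ is
\[
J=B^T\operatorname{diag}(u)\,A .
\]
Since $\operatorname{diag}(u)$ is positive definite, $\operatorname{rank}J\ge\dim(\operatorname{im}A\cap\operatorname{im}B)$. This dimension is the same over $\R$ and over $\C$.

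Choose $\tilde b\ne b$ as follows. If $b$ is algebraic, take another root of its minimal polynomial. Otherwise take another transcendental number. Then $\tilde b\ne1$. The minors of $Q+bP$ are rational polynomials in $b$, so $X=\ker(Q+\tilde bP)\subset\C^n$ also has dimension $k$. On $X$ the map $P$ is injective, and
\[
A=(1-\tilde b)P,\qquad B=(b-\tilde b)P .
\]
So the $k$-dimensional space $PX$ lies in both images, and $\operatorname{rank}J\ge k$. By the Jacobian criterion, $\operatorname{trdeg}_\R\R(g)\le n-k$. This contradicts \eqref{low}.
\end{proof}

\section{Appendix}

\emph{Computations in the proof of Proposition \ref{typeI} for $b=2$.}

We know that $m_3=m_4$, and we must prove $m_1=m_2$. Equations \eqref{dz} are homogeneous in the masses, so we may assume $m_1+m_2=1$. Put
\[
\sigma=m_1m_2\le\tfrac14,\quad v=(m_1-m_2)^2=1-4\sigma,\quad g=1-3\sigma,\quad k=2m_3,\quad y=m_3^2\xi^2 .
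\]
Then $m=1+k$. With $\eta=\xi^2$ we have $t_{ij}=t_i+O(\xi^3)$, where $t_i=m_i^2y$, and $\beta=O(\xi^2)$. By \eqref{Phi} and \eqref{coef},
\begin{equation}\label{app}
\sum_{i=1}^2\bigl(2t_i\alpha_i-6t_i^2\alpha_i+\xi^2t_i\alpha_i^3\bigr)=O(\xi^5).
\end{equation}
Here $\alpha_1=-(\Delta_2e_{12}+\Delta_1e_{34})/(\Delta_1+\Delta_2)$, and $\alpha_2$ is obtained by exchanging $\Delta_1$ and $\Delta_2$. Up to $O(\xi^3)$, equations \eqref{dz} give
\[
\frac{\Delta_i}{\Delta_1+\Delta_2}=m_i(1-t_i+gy),\qquad t_{12}-1=k(1-\sigma y),\qquad t_{34}-1=\frac{1-gy}k .
\]
Since $e_{ij}=\pm m_im_j(t_{ij}-1)t_{ij}^{-1/2}$, we get, with the same error,
\[
e_{12}=e_{12}^0\Bigl(1-\sigma y+\frac{k\sigma y}{2m}\Bigr),\qquad e_{34}=e_{34}^0\Bigl(1-gy+\frac{gy}{2m}\Bigr),
\]
where $(e_{12}^0)^2=\sigma^2k^2/m$ and $(e_{34}^0)^2=k^3/(16m)$. Moreover,
\[
t_1\alpha_1+t_2\alpha_2=-e_{12}(\sigma y+\sigma vy^2)-e_{34}(gy-\sigma vy^2)+O(\xi^5).
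\]
The terms of order $\xi^2$ in \eqref{app} give $L:=\sigma e_{12}^0=-ge_{34}^0$. Squaring, we obtain $k=16\sigma^4/g^2$ and $L^2\xi^2=4\sigma^4y/m$. To leading order, $t_1\alpha_1=-t_2\alpha_2=Ly\sigma(m_1-m_2)/g$. Hence, up to $O(\xi^5)$,
\begin{gather*}
\sum t_i\alpha_i=-Ly^2\Bigl(2v+\frac{\sigma v}g+\frac{k\sigma-g}{2m}\Bigr),\qquad \sum t_i^2\alpha_i=Ly^2\,\frac{\sigma v}g,\\
\xi^2\sum t_i\alpha_i^3=-Ly^2\,\frac{4\sigma^3v^2(1-2\sigma)}{mg^3}.
\end{gather*}
Insert these in \eqref{app} and multiply by $-mg^3/(Ly^2)$. Using $mg^2=g^2+16\sigma^4$, we find
\begin{align*}
0&=4v(1-\sigma)(g^2+16\sigma^4)+g(16\sigma^5-g^3)+4\sigma^3v^2(1-2\sigma)\\
&=v\,(3-20\sigma+38\sigma^2-12\sigma^3+39\sigma^4-20\sigma^5).
\end{align*}
For $\sigma\le\frac14$ the last factor is at least $3-20\sigma+35\sigma^2$, which is positive. So $v=0$, that is, $m_1=m_2$. \qed

\end{document}
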